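\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[hcentering,hscale=0.72,vscale=0.79]{geometry}

\newtheorem*{mainthm}{Main Theorem}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newlist{enumthm}{enumerate}{1}
\setlist[enumthm,1]{label=\textup{(\roman*)}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
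\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mat}{\mathbf{M}}

\begin{document}
\title[Primitive association schemes with prescribed algebra]{Primitive association schemes with prescribed algebra and noncyclotomic cosine vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The realization cone of a transitive $G$-set is governed by its centralizer algebra, and character theory restricts this algebra and the cosine vectors. Association schemes have the same realization theory, but no group. We show that the restrictions then disappear, even for primitive schemes.

Our main result turns a suitable orthogonal decomposition of the identity of a rational algebra into infinitely many primitive schemes with explicit parameters. It follows that every semisimple $\Q$-algebra with positive involution is, up to factors $\Q$, the adjacency algebra of a primitive scheme. We also obtain primitive symmetric schemes of rank five with noncyclotomic eigenvalues. Thus Norton's question has a negative answer for primitive schemes, in the smallest rank left open by Herman and Maleki.
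\end{abstract}
\maketitle

\section{Introduction}
Let a finite group $G$ act transitively on a set $\Omega$, such as the vertex set of an abstract regular polytope. In McMullen's theory~\cite{McM89,McM14}, a realization of $\Omega$ is determined up to congruence by its matrix of inner products. The matrices that occur are the positive semi-definite ones commuting with $G$. Ladisch~\cite{Lad} described this \emph{realization cone} in terms of the simple factors of the centralizer algebra. He also expressed the cosine vector of a pure realization of essential Wythoff dimension one through a character of $G$ \cite[Corollary~6.2]{Lad}. Its entries are therefore algebraic, as McMullen had guessed, and they even lie in a cyclotomic field.

Much of this theory uses the group only through the centralizer algebra and its basis of $(0,1)$-matrices. An \textbf{association scheme} on $\Omega$ is a set of nonzero $(0,1)$-matrices indexed by $\Omega$ which contains the identity $I$, sums to the all-one matrix $J$, is closed under transposition, and spans a $\Q$-algebra. This is the \textbf{adjacency algebra}, and its dimension is the \textbf{rank}. The scheme is \textbf{commutative} if the algebra is, and \textbf{symmetric} if all the matrices are. It is \textbf{primitive} if every matrix other than $I$ describes a connected digraph. The orbits of $G$ on $\Omega\times\Omega$ form a scheme, which is primitive exactly when the action is. Primitive schemes are the building blocks of the theory.

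Which algebras, and which cosine vectors, occur when there is no group? The best known form of this question was posed by Norton in 1980 and recorded by Bannai and Ito~\cite{BI}: do the eigenvalues of a commutative scheme always lie in a cyclotomic field? See~\cite{HM,LM} for recent accounts. Munemasa~\cite{Mun} showed that they do when the Krein parameters are rational, and a positive answer for primitive schemes would determine the character tables of all schemes of prime order~\cite{HU}. Herman and Maleki~\cite{HM} proved that the answer is positive in rank at most four, and for nonsymmetric schemes of rank five. For symmetric rank five they found feasible noncyclotomic parameter sets, but no scheme.

We answer these questions by means of an existence theorem. An \emph{involution} of an algebra is an anti-automorphism $a\mapsto a^*$ whose square is the identity.

\begin{mainthm}
Let $\cA$ be a finite-dimensional $\Q$-algebra with involution, and let $\chi$ be the character of a faithful $\cA$-module over $\Q$. Suppose that $\cA$ has a basis $b_1,\dots,b_d$ such that
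\begin{enumthm}
\item $b_1+\dots+b_d=1$, and the involution permutes the $b_i$;
\item $\chi(b_ib_j^*)=0$ for $i\neq j$, and $\chi(b_ib_i^*)>0$;
\item the structure constants of the basis lie in $\Z[1/2]$.
\end{enumthm}
Fix a power of two $g>\chi(1)$, and put $\pi_i=\chi(b_i)/g$. Then for infinitely many powers $q$ of two there is an injective, non-unital homomorphism $\rho\colon\cA\to\mat_{q^2}(\Q)$, with $\rho(a^*)=\rho(a)^\T$ and $\rho(a)J=0$, such that the matrices
\begin{equation}\label{e:main}
 A_i=q\,\rho(b_i)-q\pi_iI+\pi_iJ\qquad(1\le i\le d),
\end{equation}
together with $I$ and $A_0=J-I-\sum_{i=1}^dA_i$, form a primitive association scheme. Its adjacency algebra is isomorphic to $\cA\times\Q\times\Q$.
\end{mainthm}

If the $b_i$ are orthogonal idempotents, these are the parameters of the classical schemes obtained by merging parallel classes in an affine plane of order $q$. The point is that the $b_i$ need not be idempotent, nor commute. Condition~(iii) is necessary when $q$ is a power of two, as one sees by comparing entries in $\rho(b_i)\rho(b_j)$.

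In Section~\ref{s:appl} we deduce that every semisimple $\Q$-algebra with positive involution is, up to factors $\Q$, the adjacency algebra of a primitive scheme. Positivity is necessary, so this determines the simple factors, Schur indices and splitting fields of primitive schemes. We also obtain primitive symmetric schemes of rank five whose splitting field has Galois group $S_3$. By~\cite{HM}, no smaller rank is possible.

The framework of the proof is the construction of strongly regular graphs by Wallis and Fon-Der-Flaass~\cite{Wal,FDF}, extended by Muzychuk~\cite{Muz}: the point set is divided into fibres, and characters of different fibres are linked along the blocks of a design. Schemes have been built in a similar way from disjoint weighing matrices~\cite{KST}. Our links carry an arbitrary algebra. Section~\ref{s:dyadic} provides a representation of $\cA$ over $\Z[1/2]$. In Section~\ref{s:flat} we show that its entries can be prescribed up to sign and scale, and in Section~\ref{s:signs} we control the signs. In Section~\ref{s:proof} many small entries are made to add up coherently, so that pairs in different fibres can be merged with pairs in the same fibre. This merging gives both primitivity and the small rank.

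Two deeper results are quoted: strong approximation for quadratic forms, and a theorem on decompositions of dense graphs.

\section{Dyadic representations}\label{s:dyadic}
Throughout, $R=\Z[1/2]$. Until the end of Section~\ref{s:proof} we assume the hypotheses of the Main Theorem, and we put $\tau=\chi/g$.

By (i) and (iii), $\cO=\bigoplus_iRb_i$ is a ring stable under the involution. It stabilizes an $R$-lattice in every $\cA$-module, so $\pi_i\in R$. From (i) and (ii) we get $\tau(b_i)=\tau(b_i1^*)=\tau(b_ib_i^*)$, and so
\begin{equation}\label{e:orth}
 \tau(b_ib_j^*)=\delta_{ij}\pi_i,\qquad \pi_i>0,\qquad \pi_0:=1-\sum_{i=1}^d\pi_i>0 .
\end{equation}
Moreover $\pi_i=\pi_j$ if $b_j=b_i^*$. Let $\cL=\Hom_R(\cO,R)$, with basis $\beta_1,\dots,\beta_d$ dual to the $b_i$ and involution $\bar f(a)=f(a^*)$. Thus $\tau=\sum_i\pi_i\beta_i=\bar\tau$.

A \textbf{representation} is a linear, multiplicative map $\rho\colon\cA\to\mat_n(\Q)$ with $\rho(a^*)=\rho(a)^\T$. We do not require $\rho(1)=I$. Its entries $\rho_{xy}$ are linear forms on $\cA$, and $\rho_{yx}=\overline{\rho_{xy}}$. We call $\rho$ \textbf{balanced} if $\rho_{xx}=\tau$ for all $x$. In that case
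\begin{equation}\label{e:moment}
 \frac1n\sum_{x\ne y}\rho_{xy}(a)\rho_{xy}(b)=\tau(ab^*)-\tau(a)\tau(b).
\end{equation}

We need the following consequence of strong approximation: \emph{a positive definite unimodular $R$-lattice of rank at least $5$ has an orthonormal basis if its rational span has one.} Indeed, such a lattice lies in the genus of the standard lattice. This genus is a single spinor genus, and hence a single class, since the space is isotropic over $\Q_2$ \cite[\S\S102, 104]{OM}.

\begin{lemma}\label{l:start}
There is a balanced representation whose degree is a power of two and whose off-diagonal entries generate the $R$-module $\cL$.
\end{lemma}
\begin{proof}
Call a form on a right $\cA$-module invariant if $\langle xa,y\rangle=\langle x,ya^*\rangle$. By~\eqref{e:orth}, $\tau(ab^*)$ is a positive definite invariant form on $\cA$. So $\cA$ is semisimple, and every module has such a form.

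Let $M$ afford $\chi$. Then $M^k\cong\cA\oplus M'$ for some power of two $k$. Choose an $\cO$-stable $R$-lattice $\Lambda=\cO\oplus\Lambda'$ in $M^k$, and a positive definite invariant form with values in $R$ on $\Lambda$. The dual lattice $\Lambda^\#$ is $\cO$-stable, and $N\Lambda^\#\subseteq\Lambda$ for some positive integer $N$.

We use Zarhin's trick~\cite{Zar}. By the four-square theorem there is an integral $4\times4$ matrix $s$ with $ss^\T=(N-1)I$. Put
\[ \Gamma=\{(x,y)\in(\Lambda^\#)^4\oplus(\Lambda^\#)^4\mid y-xs\in\Lambda^4\}. \]
The form has values in $R$ on $\Gamma$, and $[\Gamma:\Lambda^8]=[\Lambda^\#:\Lambda]^4$. So $\Gamma$ is unimodular. It is $\cO$-stable, and $0\oplus\Lambda^4$ is a direct summand of it as an $R$-module. Hence some $e\in\Gamma$ gives an $R$-split injection $\cO\to\Gamma$, $a\mapsto ea$. Every element of $\cL$ is therefore of the form $a\mapsto\langle ea,e'\rangle$ with $e'\in\Gamma$.

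The rational span of $\Gamma^4$ has an orthonormal basis, again by the four-square theorem. Hence so does $\Gamma^4$. We obtain a representation with character $32k\chi$ whose entries generate $\cL$. Add zero rows and columns to get a representation $\sigma$ of degree $n=32kg$. Then $\frac1n\sum_x\sigma_{xx}=\tau$, and some $\sigma_{xx}$ is zero.

Index the rows by $\Z/n$, and let $H$ be a Hadamard matrix of order $n$. Let $\rho$ be $\sigma\otimes I_n$, written in the orthonormal basis
\[ n^{-1/2}\sum_xH_{rx}\,e_x\otimes e_{x+j}\qquad(r,j\in\Z/n). \]
Then $\rho$ is balanced, and the entries of $\rho$ and $\sigma$ are $R$-linear combinations of each other. Let $\cL'$ be generated by the off-diagonal entries of $\rho$. Then $\cL'+R\tau=\cL$. Also $\rho\equiv\tau I$, and hence $\sigma\equiv\tau I$, modulo $\cL'$. As some $\sigma_{xx}$ is zero, $\tau\in\cL'$.
\end{proof}

\section{Prescribing the entries}\label{s:flat}
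In this section $\cM$ is a free $R$-module of finite rank with a linear involution $v\mapsto\bar v$. A \textbf{weighted graph} is a square matrix $C$ over $\cM$ with zero diagonal and $C_{yx}=\overline{C_{xy}}$, whose order is a power of two. Its \emph{edges} are the pairs $\{x,y\}$ with $C_{xy}\neq0$. A weighted graph is \textbf{derived} from $C$ if it equals $U(C\oplus\dots\oplus C)U^\T$ for a real orthogonal matrix $U$.

Derivation preserves the second moment of the entries and the module that they generate, as long as only powers of two enter the denominators. The next result shows that, up to signs and scale, nothing else is preserved.

\begin{thm}\label{t:flat}
Let $C$ be a weighted graph of order $n$ whose entries generate $\cM\ne0$. Let $v_1,\dots,v_k$ be nonzero generators of $\cM$, and let $r_1,\dots,r_k\in R$ be positive, with
\begin{equation}\label{e:hyp}
 \frac1n\sum_{x,y}C_{xy}\otimes C_{xy}=\sum_lr_l\,v_l\otimes v_l .
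\end{equation}
Then there are a derived weighted graph, a number $c\in2^{\Z}$, and a labelling of the edges by $1,\dots,k$ with the following properties. An edge with label $l$ has entry $\pm cv_l$ in one of its orientations, and every vertex lies on exactly $r_l/c^2$ edges with label $l$.
\end{thm}

The proof superposes edges two at a time, using a design. A \textbf{pairing} on $[n]=\{1,\dots,n\}$ is a collection of sets $\{(a,b),(a',b')\}$, with $a,b,a',b'$ distinct, in which no $2$-subset $\{a,b\}$ is used twice. It divides the ordered pairs of distinct elements into \textbf{classes}: the given sets, their reverses, and singletons.

\begin{lemma}\label{l:design}
Let a pairing on $[n]$ be given, where $n\ge4$ is a power of two. There are a finite set $X$, a family $\cB$ of injections $[n]\to X$, and a number $m$, with $|\cB|$ and $m$ powers of two, such that:
\begin{enumthm}
\item for all $a\in[n]$ and $x\in X$, exactly $m/n$ members of $\cB$ map $a$ to $x$;
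\item for $x\neq x'$ in $X$, the pairs $(B^{-1}x,B^{-1}x')$, taken over all $B\in\cB$ whose image contains $x$ and $x'$, run exactly once through one class, unless there is no such $B$.
\end{enumthm}
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the partition of the $2$-subsets of $[n]$ induced by the pairing, and put $X_0=\FF_2^{\mathcal K}$. Let $\cF$ consist of all $\phi\colon[n]\to X_0$ such that $\phi(a)_\kappa\ne\phi(b)_\kappa$ whenever $\{a,b\}\in\kappa$. These maps are injective, $|\cF|$ is a power of two, and $\phi(a)$ is equidistributed on $X_0$. The members of each $\kappa$ are disjoint. So for $\{a,b\}\in\kappa$, the pair $(\phi(a),\phi(b))$ is equidistributed on $\{(i,j)\mid i_\kappa\neq j_\kappa\}$.

Order $X_0$, and let $P$ be its set of $2$-subsets. Let $p=\{i<j\}\in P$. By what we have just seen, the maps $\phi$ whose image contains $p$ can be divided into parts, on each of which $(\phi^{-1}i,\phi^{-1}j)$ runs once through a class. Number the parts by distinct elements of $\FF_Q$, where $Q$ is a large power of two. Let $\ell_p(\phi)$ be the number of the part containing $\phi$, and $0$ if there is none.

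We separate the parts by Wilson's inflation~\cite{Wil}. Choose $\lambda_{i,p}\in\FF_Q$ such that, for $i\ne j$, we have $\lambda_{i,p}=\lambda_{j,p}$ exactly when $p=\{i,j\}$. Put $X=X_0\times\FF_Q^P$. For $\phi\in\cF$ and $y,h\in\FF_Q^P$ with $\sum_ph_p=0$, define a member of $\cB$ by $a\mapsto(i,z)$, where
\[ i=\phi(a),\qquad z_p=y_p+\lambda_{i,p}h_p+\delta_{i,\max p}\,\ell_p(\phi). \]
Given $\phi$ and $h$, one point of the image determines $y$. This proves (i).

Now take points $(i,z)$ and $(j,z')$ with $p_0=\{i<j\}$, and let $p_0\subseteq\operatorname{im}\phi$. If both points are to lie in the image, the differences $z'_p-z_p$ for $p\neq p_0$ determine these $h_p$, and hence $h$. The only remaining condition is $z'_{p_0}-z_{p_0}=\ell_{p_0}(\phi)$. This proves (ii), since the reverse of a class is a class and distinct points with $i=j$ lie in no common image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
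Let $\cP$ be the free $R$-module on symbols $[v]$, $0\ne v\in\cM$, and put $[0]=0$. Let $\cP^+$ be the set of elements with nonnegative coefficients. Call $\sum_lr_l[v_l]\in\cP^+$ \emph{attainable} if some derived graph, of order $n'$ say, has a scale $c\in2^\Z$ and a labelling with exactly $n'r_l/(2c^2)$ edges of label $l$, each having entry $\pm cv_l$ in one orientation. This does not depend on how the sum is written: labels can be merged, and they can be split after taking enough copies. The element
\[ \mu=\frac1n\sum_{x,y}[C_{xy}] \]
is attainable with $c=1$. (If $\bar v\ne\pm v$, split the labels and use both orientations.)

\emph{Step 1: superposition.} Take a labelled derived graph $D$ of order $n'\ge4$ and a pairing of some of its oriented edges, and apply Lemma~\ref{l:design}. In the direct sum of $|\cB|$ copies of $D$, group together the $m$ indices $(B,a)$ with $B(a)=x$, for each $x\in X$. Conjugate by $m^{-1/2}H$ on each group, where $H$ is a Hadamard matrix of order $m$. The diagonal blocks are zero. The entries of the $(x,x')$-block are
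\[ \frac1m\sum_BH_{rB}H_{r'B}\,D_{B^{-1}x,\,B^{-1}x'}, \]
where the columns of $H$ are indexed separately at $x$ and at $x'$. Each class occurs in exactly $|\cB|$ blocks. An unpaired edge with entry $\pm cv$ gives blocks with all entries $\pm(c/m)v$. Paired edges with entries $\pm cf$ and $\pm cf'$ give blocks with entries $\pm(c/m)(f+f')$ and $\pm(c/m)(f-f')$. These occur equally often, because the columns of $H$ are orthogonal.

If two labels have the same number of edges, we can pair all of them, by taking two copies of $D$ and pairing across the copies. Therefore, for $\nu\in\cP^+$ and positive $r\in R$,
\begin{equation}\label{e:move}
 \nu+2r[f]+2r[f']\ \text{attainable}\ \Longrightarrow\ \nu+r[f+f']+r[f-f']\ \text{attainable}.
\end{equation}

\emph{Step 2: the converse of \eqref{e:move}.} Applying~\eqref{e:move} to $f+f'$ and $f-f'$ gives $\nu+\frac r2[2f]+\frac r2[2f']$. Its special case $f=f'$ allows us to replace every $[v]$ in $\nu$ by $\frac14[2v]$. Doubling the scale $c$ now yields $\nu+2r[f]+2r[f']$.

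Let $\sim$ be the smallest equivalence relation on $\cP^+$ that is compatible with addition and with positive scalars from $R$, and satisfies
\[ [v]\sim[-v],\qquad 2[f]+2[f']\sim[f+f']+[f-f']. \]
We have shown that attainability is invariant under $\sim$.

\emph{Step 3: $\mu\sim\mu':=\sum_lr_l[v_l]$.} In the quotient of $\cP$ by the same relations, $v\mapsto[v]$ satisfies the parallelogram law. We argue as Jordan and von Neumann do~\cite{JvN}. The symmetric map $S(u,v)=\frac14([u+v]-[u-v])$ satisfies
\[ S(u+u',v)+S(u-u',v)=2S(u,v),\qquad S(0,v)=0 . \]
So it is $R$-bilinear, and $[v]=S(v,v)$. By~\eqref{e:hyp}, $\mu$ and $\mu'$ have the same image in the quotient. This means that $\mu+\gamma\sim\mu'+\gamma$ for some $\gamma\in\cP^+$. By induction,
\[ N\mu+\gamma\sim N\mu'+\gamma\qquad\text{for all }N\geq1 . \]

Write $\alpha\preceq\alpha'$ if $\alpha+\delta\sim\alpha'$ for some $\delta\in\cP^+$. We have $[f+f']\preceq2[f]+2[f']$ and $4[f/2]\sim[f]$. So the vectors $v$ with $[v]\preceq N\mu$ for some $N$ form an $R$-submodule. It contains the entries of $C$, and so equals $\cM$. The same holds for $\mu'$. Choose a power of two $N$ with $\gamma\preceq N\mu$ and $\gamma\preceq N\mu'$, say $N\mu\sim\gamma+\delta$. Then
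\[ 2N\mu\sim N\mu+\gamma+\delta\sim N\mu'+\gamma+\delta\sim N\mu'+N\mu . \]
By symmetry $2N\mu'\sim N\mu+N\mu'$, and hence $\mu\sim\mu'$.

\emph{Step 4: regularity.} We now know that $\mu'$ is attainable. Apply Step~1 once more, with the empty pairing. By Lemma~\ref{l:design}(i), every vertex of the result lies on
$\frac m{n'}\cdot\frac{n'r_l}{c^2}\cdot m=r_l(m/c)^2$
edges with label $l$, and the new scale is $c/m$.
\end{proof}

\section{Prescribing the signs}\label{s:signs}
Fix a finite field $F$ of characteristic two such that all $\pi_i|F|$, $0\le i\le d$, are even integers. Let $\psi$ be a nontrivial additive character of $F$. Choose a function
\[ \Phi\colon F\to\{0,\beta_1,\dots,\beta_d\} \]
which takes the value $\beta_i$ exactly $\pi_i|F|$ times and satisfies $\Phi(z+1)=\overline{\Phi(z)}$. Its mean is $\tau$. Its Fourier coefficients $\gamma_t=|F|^{-1}\sum_z\psi(tz)\Phi(z)$ satisfy $\overline{\gamma_t}=\psi(t)\gamma_t$ and
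\begin{gather}
 \sum_{t\in F^*}\psi(tz)\gamma_{t\zeta}=\Phi(z/\zeta)-\tau\qquad(\zeta\in F^*),\label{e:inv}\\
 \sum_{t\in F^*}\gamma_t(a)\gamma_t(b)=\tau(ab^*)-\tau(a)\tau(b).\label{e:parseval}
\end{gather}
The second formula is Parseval's identity combined with~\eqref{e:orth}. Since $\Phi$ takes all the values $0,\beta_1,\dots,\beta_d$, the $\gamma_t$ with $t\neq0$ generate $\cL$.

We want a family of representations $\rho^t$ whose entries, as functions of $t$, are terms of~\eqref{e:inv}. Theorem~\ref{t:flat} gives this except for the signs. To correct them we use mutually unbiased bases of the kind coming from quadratic forms (compare~\cite{CCKS}).

\begin{lemma}\label{l:signs}
Let $Y_1$ be a finite set, and let signs $\eps_t(y,y')$ be given for all $t\in F^*$ and all unordered pairs $\{y,y'\}$ in $Y_1$. For every sufficiently large power $k$ of four there are orthogonal $k\times k$ matrices $U_y^t$ with the following property. For $y\neq y'$, each entry of $U_y^t(U_{y'}^t)^\T$ equals $k^{-1/2}\eps_t(y,y')\psi(tz)$, for some $z\in F$ independent of $t$.
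\end{lemma}
\begin{proof}
Tensor products multiply the signs. So we may assume that all signs are $+1$, with the possible exception of $\eps_{t_0}(y_0,y_0')$. Let $K$ be any sufficiently large field of characteristic two, with trace $\operatorname{tr}\colon K\to\FF_2$, and put $\psi_K(x)=(-1)^{\operatorname{tr}x}$. We take $k=|K|^2$.

There is an additive embedding $\iota\colon F\to K$ for which the elements $1/\iota(t)$, $t\in F^*$, are linearly independent over $\FF_2$. Indeed, the $\iota(t)$ are the distinct nonzero linear forms over $\FF_2$ in the images of a basis of $F$. Their reciprocals have distinct poles and so are independent as rational functions. Thus we only have to avoid the zeros of a fixed nonzero polynomial.

Choose distinct $\alpha_y\in K$ and additive maps $\ell_y\colon F\to K^2$, to be specified below. For $\xi,\eta\in K^2$ put
\[ U_y^t(\xi,\eta)=|K|^{-1}\psi_K\bigl(\iota(t)(\xi\cdot\eta+\alpha_y\eta_1\eta_2)+\ell_y(t)\cdot\eta\bigr). \]
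These matrices are orthogonal. For $y\neq y'$ write $\delta=\alpha_y+\alpha_{y'}$ and $(\ell_1,\ell_2)=\ell_y+\ell_{y'}$, and let $\Xi=\xi+\xi'$. Summing first over $\eta_2$, we find that the $(\xi,\xi')$-entry of $U_y^t(U_{y'}^t)^\T$ is
\[ |K|^{-1}\,\psi_K\Bigl(\frac{\iota(t)\Xi_1\Xi_2+\Xi_1\ell_2(t)+\Xi_2\ell_1(t)}{\delta}\Bigr)\,
 \psi_K\Bigl(\frac{\ell_1(t)\ell_2(t)}{\iota(t)\delta}\Bigr). \]
The first character value is an additive character of $t$, so it equals $\psi(tz)$ for some $z$.

If all signs are $+1$, take all $\ell_y=0$. Otherwise choose $e\in K$ with $\operatorname{tr}(e/\iota(t))=1$ exactly for $t=t_0$, and an additive map $\phi\colon F\to\FF_2$ with $\phi(t_0)=1$. Put
\[ \ell_{y_0}=\bigl(e(\alpha_{y_0}+\alpha_{y_0'})\phi,\ 0\bigr),\qquad \ell_{y_0'}=(0,\phi), \]
and let the other $\ell_y$ be zero. Then the last factor is $\eps_t(y,y')$.
\end{proof}

\begin{prop}\label{p:system}
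There are a finite field $E\supseteq F$, a graph $Y$, and balanced representations $\rho^t$, $t\in F^*$, indexed by the vertices of $Y$, such that the following hold.
\begin{enumthm}
\item The degree $[E:F]$ and the order $|Y|$ are powers of two, and $Y$ is regular of valency $|F^*|\,|E|^2$.
\item If $y\neq y'$ are not adjacent, then $\rho^t_{yy'}=0$. If they are adjacent, there are $z=z(y,y')\in F$ and $\zeta=\zeta(y,y')\in F^*$ such that
\[ \rho^t_{yy'}=|E|^{-1}\psi(tz)\gamma_{t\zeta}\qquad\text{for all }t\in F^*. \]
\item There is a map $\kappa\colon Y\to E$ taking distinct values on adjacent vertices, and a vertex $o$ whose neighbours can be listed without repetition as $y(\zeta,s)$, with $\zeta\in F^*$ and $s=(s_1,s_2)\in E^2$, in such a way that $\zeta(o,y(\zeta,s))=\zeta$ and $\kappa(y(\zeta,s))/\zeta$ depends only on $s_1$.
\end{enumthm}
\end{prop}
\begin{proof}
Take $\rho$ from Lemma~\ref{l:start}, and let $\cM=\cL^{F^*}$. Let $C$ be the direct sum of the $\cM$-valued matrices $(D_t(\rho-\tau I)D_t)_{t\in F^*}$, over all families $(D_t)$ of diagonal sign matrices. Its entries generate $\cM$. So do the nonzero vectors
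\[ v_{\zeta,\eps}=(\eps_t\gamma_{t\zeta})_{t\in F^*}\qquad(\zeta\in F^*,\ \eps\in\{\pm1\}^{F^*}), \]
to each of which we give the weight $2^{-|F^*|}$. On both sides of~\eqref{e:hyp}, the $(t,t')$-component vanishes for $t\neq t'$, by averaging over signs. The $(t,t)$-components agree by~\eqref{e:moment} and~\eqref{e:parseval}.

Apply Theorem~\ref{t:flat}, and add $\tau I$ to each component of the result. We get a graph $Y_1$ and a balanced representation for each $t$. Every edge has a \emph{type} $\zeta$, and its entries are $c\,\eps_t\gamma_{t\zeta}$ for certain signs $\eps_t$. Every vertex lies on $k_1=c^{-2}$ edges of each type.

Orient the edges and apply Lemma~\ref{l:signs} to their signs, choosing $k$ so that $\sqrt k/c=|E|$ for a large field $E$ with $[E:F]$ a power of two. Tensor the $t$-th representation with $I_k$ and conjugate it by $\bigoplus_yU_y^t$. This gives balanced representations $\rho^t$ on $Y=Y_1\times[k]$, where each edge of $Y_1$ has become a complete bipartite graph. Parts (i) and (ii) follow. Reversing an edge keeps $\zeta$ and replaces $z$ by $z+\zeta$.

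For (iii), let $o$ lie over $o_1\in Y_1$, and let $y_{\zeta,1},\dots,y_{\zeta,k_1}$ be the neighbours of $o_1$ of type $\zeta$. As $E$ is large, there is an injection $\kappa\colon Y_1\to E$ with $\kappa(y_{\zeta,j})=\zeta\kappa_j$, where the $\kappa_j$ span distinct $F$-lines. Lift $\kappa$ to $Y$. Since $k_1$ is a power of two, there is a map $j\colon E\to[k_1]$ with fibres of equal size. Each value $j(s_1)$ is then taken for $|E|^2/k_1=k$ pairs $s$. So we can let $y(\zeta,s)$ run through the vertices over $y_{\zeta,j(s_1)}$.
\end{proof}

\section{The construction of the schemes}\label{s:proof}
Fix the data of Proposition~\ref{p:system}. Put $w=|E|^2$ and $\Tr=\Tr_{E/F}$. Let $q$ be a large power of $|F|$, let $V$ be an $F$-vector space with $q$ elements, and let $X$ be a set of $q$ \emph{sites}. The scheme will live on $\Omega=X\times V$. A \emph{line} is a one-dimensional subspace of the dual space $V^*$.

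We take many disjoint copies of $Y$ and assign to each of their vertices $y$ a site and a nonconstant affine function $\lambda_y\colon V\to F$. We say that $y$ \emph{uses} the line spanned by the linear part of $\lambda_y$.

The edges between two sites form a \textbf{bundle} if, for one ordering of the two sites, they can be listed as $(y_s,y'_s)$, $s\in E^2$, with the following property. For all $v,v'\in V$, the function
\[ Z(s)=\frac{z(y_s,y'_s)+\lambda_{y_s}(v)+\lambda_{y'_s}(v')}{\zeta(y_s,y'_s)} \]
has the form
\begin{equation}\label{e:MM}
 Z(s)=\Tr\bigl((\delta s_1+p)s_2\bigr)+\varphi(s_1)
\end{equation}
for some $\delta\in E^*$, $p\in E$ and $\varphi\colon E\to F$. These are bent functions of Maiorana--McFarland type~\cite{McF}.

The assignment is a \textbf{placement} if every line is used exactly once at every site, no edge lies within a site, and the edges between any two distinct sites form a bundle.

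\begin{lemma}\label{l:place}
If $q$ is large and a placement exists, then the conclusion of the Main Theorem holds for $q$.
\end{lemma}
\begin{proof}
For a vertex $y$ at the site $x$ and $t\in F^*$, let $e_{y,t}\in\Q^\Omega$ be the row vector with value $\psi(t\lambda_y(v))$ at $(x,v)$ and zero outside $\{x\}\times V$. Up to sign, the vectors at $x$ are the nontrivial characters of $V$, each occurring once. So the $e_{y,t}$ have squared length $q$ and are orthogonal to each other and to the all-one vector. Put
\[ \rho(a)=\frac1q\sum_{t\in F^*}\sum_{y,y'}\rho^t_{yy'}(a)\,e_{y,t}^\T e_{y',t}, \]
where $y$ and $y'$ lie in the same copy of $Y$. This is a representation with $\rho(a)J=0$. It is orthogonally similar to a direct sum of copies of the $\rho^t$ and of zero.

Within a site only diagonal entries of the $\rho^t$ contribute, so
\[ q\,\rho_{(x,v),(x,v')}=(q\delta_{vv'}-1)\tau . \]
For distinct sites, ordered as in the definition of a bundle, Proposition~\ref{p:system}(ii) and~\eqref{e:inv} give
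\[ q\,\rho_{(x,v),(x',v')}=\frac1{|E|}\sum_{s\in E^2}\bigl(\Phi(Z(s))-\tau\bigr). \]
Use~\eqref{e:MM}. If $\delta s_1+p\neq0$, then $Z(s)$ is equidistributed on $F$ as $s_2$ varies, and the sum over $s_2$ vanishes. Hence the right-hand side equals $\Phi(\varphi(p/\delta))-\tau$.

The set $\{0,\beta_1,\dots,\beta_d\}$ is stable under the involution. So every off-diagonal entry of $q\rho+\tau J$ lies in this set, and the diagonal entries are $q\tau$. Evaluating at $b_i$, we see that the matrices~\eqref{e:main} are $(0,1)$-matrices with zero diagonal and disjoint supports. Transposition permutes them. Their row and column sums are $\pi_iq(q-1)$, and those of $A_0$ are $(\pi_0q+1)(q-1)$, so none is zero.

Thus $I,A_0,\dots,A_d$ are linearly independent, and they span the algebra $\rho(\cA)+\Q I+\Q J$. They form a scheme, $\rho$ is injective, and the algebra is $\cA\times\Q\times\Q$.

Finally, the norm of $\rho(b_i)$ is bounded independently of $q$. So each $A_i$, $0\le i\le d$, has norm $O(q)$ on the orthogonal complement of the all-one vector, while its valency is $\pi_iq^2+O(q)$. If the digraph $A_i$ were disconnected, its valency would be an eigenvalue on that complement. The scheme is therefore primitive for large $q$.
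\end{proof}

It remains to find a placement. Most of it will consist of blocks that use lines in sets of size $w$. Since the number of lines is odd, these blocks cannot suffice, and we need a second kind. The next lemma prepares for it. Its first condition is a variant of the Sidon sets of Bose and Chowla~\cite{BC}.

\begin{lemma}\label{l:sidon}
There are a finite field $L\supseteq E$ with $[L:E]\geq4$, a homomorphism $\eta\colon L^*\to F^*$ which is the identity on $F^*$, and elements $\vartheta_{f,e}\in L$, for $f\in F^*$ and $e\in E$, such that:
\begin{enumthm}
\item the $\vartheta_{f,e}$ satisfy no nonzero polynomial equation of degree at most $2$ over $E$;
\item for all $e,e'\in E$, the value $\eta(\vartheta_{f,e}+e')$ does not depend on $f$.
\end{enumthm}
\end{lemma}
\begin{proof}
Let $[L:E]$ be a large power of two. Then $[L:F]$ is prime to $|F^*|$, so $F^*$ is a direct factor of $L^*$, and $\eta$ exists. By the pigeonhole principle, the function $e'\mapsto\eta(\vartheta+e')$ on $E$ is the same for all $\vartheta$ in some set $\Theta\subseteq L\setminus E$ with $|\Theta|\ge(|L|-|E|)/|F|^{|E|}$. The product of the finitely many polynomials in (i) has degree independent of $L$. For large $L$, it does not vanish on all tuples from $\Theta$.
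\end{proof}

Put $H=\ker\eta$ and $P_f(s)=\vartheta_{f,s_1}+s_2$. Then $L^*=F^*\times H$, and by (ii),
\begin{equation}\label{e:bij}
 (f,\mu)\mapsto f\mu P_f(s)\quad\text{is a bijection }F^*\times H\to L^*\text{ for each }s\in E^2 .
\end{equation}
Everything chosen so far is independent of $q$. Embed $L$ in $V^*$ as an $F$-subspace. Choose injective $F$-linear maps $\omega,\omega'\colon E^2\to L$ whose images $W$ and $W'$ meet trivially.

For $\lambda\in V^*\setminus L$, the $w$ lines meeting $\lambda+W$ form a \emph{narrow slot}, and the $w^2$ lines meeting $\lambda+W+W'$ form a \emph{wide slot}. The lines not contained in $L$ are partitioned into wide slots, and each wide slot is partitioned into narrow slots.

\subsection*{Ordinary blocks}
Suppose we are given an embedding of $Y$ in the complete graph on $X$, and a narrow slot at each of its sites. Take copies $Y_u$, $u\in E^2$. Put the vertex $y$ of $Y_u$ at the site of $y$, with the function
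\begin{equation}\label{e:ord}
 \lambda+\omega(u)+\Tr(\kappa(y)u_1u_2),
\end{equation}
where $\lambda$ defines the slot. This fills the slots.

The $w$ copies of an edge $(y,y')$ form a bundle. Indeed, with $\zeta=\zeta(y,y')$, the function $Z(u)$ is the sum of an $F$-affine function of $u$ and
\[ \Tr\bigl(\zeta^{-1}(\kappa(y)+\kappa(y'))u_1u_2\bigr). \]
Here $\kappa(y)+\kappa(y')\ne0$, and every $F$-linear form on $E$ is $u_2\mapsto\Tr(pu_2)$ for some $p$. The argument still works if, at each vertex, we multiply $\omega(u)$ by an element of $F^*$ and add a constant, both independent of $u$.

\subsection*{Special blocks}
A special block has distinct sites of three kinds:
\begin{itemize}
\item sites $x_u$, for $u\in E^2$;
\item sites $x_{f,\mu}$, for $(f,\mu)\in F^*\times H$, each with a wide slot;
\item sites $x_{h,y}$, for $h\in H$ and $y\in Y$ neither equal nor adjacent to $o$, each with a narrow slot.
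\end{itemize}
Take copies $Y_{h,u}$, for $h\in H$ and $u\in E^2$. We place the vertices of $Y_{h,u}$ as follows.

The vertex $o$ goes to $x_u$, with the function $h\in L\subseteq V^*$. A vertex $y$ neither equal nor adjacent to $o$ goes to $x_{h,y}$, with the function~\eqref{e:ord}. A neighbour $y=y(\zeta,s)$ of $o$ goes to $x_{f,\mu}$, where $(f,\mu)$ is determined via~\eqref{e:bij} by
\begin{equation}\label{e:where}
 f\mu P_f(s)=h/\zeta .
\end{equation}
It receives the function
\begin{equation}\label{e:spec}
 \zeta\bigl(\lambda+\omega'(s)+\omega(u)+\Tr(s_1s_2)\bigr)+z(o,y)+\Tr(\kappa(y)u_1u_2),
\end{equation}
where $\lambda$ defines the wide slot at $x_{f,\mu}$.

\begin{lemma}\label{l:special}
A special block uses each line of $L$ once at each $x_u$, and fills the slots at its other sites. No edge lies within a site. If two of its sites are joined by an edge, then the edges between them form a bundle.
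\end{lemma}
\begin{proof}
The set $H$ represents the lines of $L$. Given $(f,\mu)$ and $s$, equation~\eqref{e:where} has exactly one solution $(h,\zeta)$. So the vertices at $x_{f,\mu}$ are indexed by the pairs $(s,u)$, and they fill the wide slot. The narrow slots are filled as before.

It also follows that the edges from $x_u$ to $x_{f,\mu}$ are indexed by $s\in E^2$. By~\eqref{e:where} and~\eqref{e:spec}, they have
\[ Z(s)=\bigl(f\mu P_f(s)\bigr)(v)+\bigl(\lambda+\omega'(s)+\omega(u)\bigr)(v')+\Tr(s_1s_2)+\Tr\Bigl(\frac{\kappa(y(\zeta,s))}{\zeta}u_1u_2\Bigr). \]
The last term depends only on $s_1$, by Proposition~\ref{p:system}(iii). The first two terms add up to a function of $s_1$ plus an $F$-linear function of $s_2$ alone. So $Z$ has the form~\eqref{e:MM}, and these edges form a bundle.

Now fix $h$. The site of a vertex $y\neq o$ of $Y_{h,u}$ does not depend on $u$. Let $X_h$ be the set of these sites. Write $\equiv$ for congruence modulo $F^*$. If $y(\zeta,s)$ and $y(\zeta',s')$ both go to $x_{f,\mu}$, then $P_f(s)\equiv P_f(s')$. By Lemma~\ref{l:sidon}(i) we get $s=s'$, and then $\zeta=\zeta'$. So $Y-o$ is mapped bijectively onto $X_h$.

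We claim that $|X_h\cap X_{h'}|\le1$ for $h\ne h'$. Only sites of the second kind can be common. Suppose that $x_{f,\mu}$ and $x_{f',\mu'}$ both are. Then
\[ \mu P_f(s)\equiv h\equiv\mu'P_{f'}(s'),\qquad \mu P_f(\tilde s)\equiv h'\equiv\mu'P_{f'}(\tilde s') \]
for suitable arguments, with $s\neq\tilde s$. Hence $P_f(s)P_{f'}(\tilde s')\equiv P_{f'}(s')P_f(\tilde s)$. By Lemma~\ref{l:sidon}(i), this remains true when the $\vartheta_{f,e}$ are replaced by indeterminates. Unique factorization gives $(f,s)=(f',s')$. Then $\mu\equiv\mu'$, so $\mu=\mu'$, which proves the claim.

Therefore the edges between two sites of the second or third kind, if there are any, are the $w$ copies of one edge of $Y-o$, for one value of $h$. They form a bundle, by the argument given for ordinary blocks.
\end{proof}

To complete the placement we use a theorem of Barber, K\"uhn, Lo and Osthus~\cite{BKLO}, which goes back to Gustavsson. We state it for a regular graph $Y$ of valency $\Delta\geq1$. \emph{There is $\eps>0$ such that the edges of every sufficiently large graph $\Gamma$ can be partitioned into copies of $Y$, provided that its minimum degree is at least $(1-\eps)|\Gamma|$, all its degrees are divisible by $\Delta$, and its number of edges is divisible by that of $Y$.}

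\begin{proof}[Proof of the Main Theorem]
Let $q$ be a sufficiently large power of $|F|$, and take $X=E^2\times\Z/(q/w)$. Number the sites of the second and third kind in a special block by $j=1,2,\dots$. For each $r\in\Z/(q/w)$ we set up one special block, with $x_u=(u,r)$ and with $j$-th site $(0,r+3^j)$.

The numbers $0,3,9,\dots$ have distinct differences. So for large $q$, no pair of sites is joined in two different blocks. Every site occurs exactly once as some $x_u$, and at most once in each of the other roles. Hence we can choose the required slots to be disjoint, and every site is joined to a bounded number of others. At every site all lines of $L$ are now used, and the unused lines form a union of narrow slots. Let $n_x$ be the number of these slots at $x$.

Let $\Gamma$ be the graph of those pairs of sites that are not yet joined. Put $\Delta=|F^*|w$, the valency of $Y$. A bundle has $w$ edges, so a site at which $N$ lines are used is joined to $|F^*|N$ sites. There are $(q-1)/|F^*|$ lines in all, and so
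\[ \deg_\Gamma(x)=q-1-|F^*|N=\Delta n_x . \]
The special blocks use $q|H||Y|$ lines in total. Thus
\[ \sum_xn_x=\frac qw\Bigl(\frac{q-1}{|F^*|}-|H||Y|\Bigr). \]
This is divisible by the power of two $|Y|$ when $q$ is large. So the number of edges of $\Gamma$ is divisible by that of $Y$. The complement of $\Gamma$ has bounded degree, and therefore $\Gamma$ decomposes into copies of $Y$.

The site $x$ lies in exactly $n_x$ of these copies. Give each of them one of the unused slots at $x$, and set up an ordinary block on each copy. The result is a placement, and Lemma~\ref{l:place} finishes the proof.
\end{proof}

\section{Algebras, splitting fields and cosine vectors}\label{s:appl}
In this section, $\Tr$ denotes the trace of the regular representation. An involution of a semisimple $\Q$-algebra is \textbf{positive} if $\Tr(aa^*)>0$ for $a\neq0$. Transposition is a positive involution of every adjacency algebra, and it preserves each simple factor. We now prove the converse.

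\begin{thm}\label{t:all}
Let $\cA$ be a semisimple $\Q$-algebra of dimension $d$ with a positive involution. There are infinitely many primitive association schemes whose adjacency algebra is isomorphic to $\cA\times\Q^{d+1}$, with transposition corresponding to the given involution.
\end{thm}
\begin{proof}
The symmetric and the skew elements are orthogonal for the form $\Tr(ab^*)$. So $\cA$ has an orthogonal basis $1_\cA,s_1,\dots,s_{d-1}$ with $s_i^*=\pm s_i$. After multiplying all the $s_i$ by a suitable common integer, its structure constants are integers. Then $n_i=\Tr(s_is_i^*)$ is a positive integer.

Consider $\cA\times\Q^{d-1}$, and let $e_1,\dots,e_{d-1}$ be the primitive idempotents of the second factor. Let $\chi$ be the character which equals $\Tr$ on $\cA$ and has $\chi(e_i)=n_i$. The elements
\[ 1_\cA,\qquad \tfrac12(e_i+s_i),\qquad\tfrac12(e_i-s_i)\qquad(1\le i<d) \]
sum to the identity, are permuted by the involution, and form an orthogonal basis for $\chi(ab^*)$. Their $R$-span is the ring spanned by $1_\cA$, the $s_i$ and the $e_i$. So the Main Theorem applies.
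\end{proof}

The \textbf{splitting field} of a commutative scheme is the field generated by the eigenvalues of its matrices.

\begin{cor}\label{c:fields}
\leavevmode
\begin{enumthm}
\item A simple $\Q$-algebra is a factor of the adjacency algebra of a primitive scheme if and only if it has a positive involution.
\item A number field is the splitting field of a primitive commutative scheme if and only if it is Galois over $\Q$ and totally real or CM. It is the splitting field of a primitive symmetric scheme if and only if it is Galois and totally real.
\end{enumthm}
\end{cor}
\begin{proof}
Part (i) is immediate from Theorem~\ref{t:all}. A number field has a positive involution exactly when it is totally real, with the trivial involution, or CM, with complex conjugation \cite[\S21]{Mum}. The Galois closure of a compositum of such fields is again totally real or CM, and it is totally real if all the fields are. This gives necessity in (ii). For sufficiency, apply Theorem~\ref{t:all} to the field itself.
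\end{proof}

The division algebras with positive involution were classified by Albert; see \cite[\S21]{Mum}. They include, for every $m$, the algebra of index $m$ over $\Q(\sqrt{-1})$ with invariants $1/m$ and $-1/m$ at the two primes above $5$. So all these algebras occur in primitive schemes. For a transitive $G$-set, by contrast, the centre of a simple factor of index $m$ is an abelian field containing the $m$-th roots of unity, by a theorem of Benard and Schacher~\cite{BS}.

We return to realizations. Following the case of $G$-sets, define the realization cone of a scheme as the set of positive semi-definite matrices in the real span of its adjacency algebra. For a symmetric scheme, the extreme rays are spanned by the primitive idempotents, which give the \emph{pure} realizations. If $A_i$ has valency $k_i$ and acts on such an idempotent by the eigenvalue $\theta_i$, then the corresponding entry of the cosine vector is $\theta_i/k_i$.

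\begin{cor}
A subfield of $\mathbb R$ is generated by the cosine vector of a pure realization of a primitive symmetric scheme if and only if it is a totally real number field.
\end{cor}
\begin{proof}
The cosines generate the image of the adjacency algebra under a homomorphism to $\mathbb R$. This image is totally real. By Theorem~\ref{t:all}, every totally real number field is such an image.
\end{proof}

Finally, we show that noncyclotomic eigenvalues appear in the smallest possible rank.

\begin{thm}\label{t:five}
There are infinitely many primitive symmetric association schemes of rank five whose splitting field has Galois group $S_3$ over $\Q$.
\end{thm}
\begin{proof}
The polynomial $x^3-73x-146$ is Eisenstein at $73$. Its discriminant $73^2\cdot184$ is positive and not a square. So a root $\theta$ generates a totally real cubic field $\cA$ whose Galois closure has group $S_3$. Take the trivial involution, $\chi=\Tr$, and
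\[ b_1=\frac{\theta^2+5\theta}{128},\qquad b_2=\frac{\theta^2-11\theta}{128},\qquad b_3=1-b_1-b_2 . \]
The traces of $\theta,\theta^2,\theta^3,\theta^4$ are $0$, $146$, $438$, $10658$. It follows that
\[ \Tr(b_1b_2)=0,\qquad \Tr(b_i^2)=\Tr(b_i)=\frac{73}{64}\quad(i=1,2). \]
Hence $b_3$ is orthogonal to $b_1$ and $b_2$. Since $b_1-b_2=\theta/8$, the $R$-span of the $b_i$ is the ring $R[\theta]$. The Main Theorem gives primitive symmetric schemes with adjacency algebra $\cA\times\Q\times\Q$.
\end{proof}

\begin{example}
Take $g=4$ in the last proof. Then $\pi_1=\pi_2=73/256$, $\pi_3=46/256$ and $\pi_0=1/4$. The scheme has $q^2$ points, and the eigenvalues of $A_1$ are
\[ \frac{73\,q(q-1)}{256},\qquad -\frac{73\,q}{256},\qquad \frac{q\,(2\theta^2+10\theta-73)}{256}, \]
where $\theta$ runs through the three roots of $x^3-73x-146$. Each of the three irrational eigenvalues has multiplicity $q(q-1)/4$, and none lies in a cyclotomic field.
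\end{example}

\begin{remark}
The values of $q$ given by our proof are very large, and we do not decide the small parameter sets listed in~\cite{HM}. The orders of our schemes are powers of two, so Norton's question for schemes of prime order is also not settled here.
\end{remark}

\end{document}
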